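\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On the hybrid and twisted spectral large sieve inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of magnitude of the norm in the hybrid large sieve for Maass forms, where the twist $n^{i\tau}$ is averaged over a range no longer than the spectral range. We do the same for the large sieve of Deshouillers, Iwaniec and Luo, where the twist is $n^{it_j}$. Both norms can exceed the size of the family plus the length of the sum by a power.
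\end{abstract}

\maketitle

\section{Introduction}
\subsection{Notation and motivation}
Let $(u_j)$ be an orthonormal basis of Maass cusp forms on $\Gamma_1(q) \backslash \mathbb{H}$, for the measure $y^{-2}dx\,dy$. Write the Laplace eigenvalue of $u_j$ as $1/4+t_j^2$, and its Fourier expansion as
\begin{equation}
u_j(x+iy) = (y \cosh \pi t_j)^{1/2} \sum_{n \neq 0} \nu_j(n) K_{it_j}(2\pi |n| y) e(nx).
\end{equation}
The main case is $q=1$. There a Hecke basis has $\nu_j(n) = \nu_j(1)\lambda_j(n)$ for $n \geq 1$, with $|\nu_j(1)|^2 = t_j^{o(1)}$ by \cite{IwSmall, HL}. Whenever we restrict $t_j$ by an inequality, it is understood that $t_j$ is real and nonnegative.

Let $\mathcal{A}(N)$ be the set of vectors ${\bf a} = (a_n)$ with $|{\bf a}|^2 = \sum_n |a_n|^2 = 1$ that are supported on an interval $[M,2M]$ with $1 \leq M \leq N$. We study the \emph{hybrid} norm
\begin{equation}
\mathcal{H}_q(U,T,N) = \max_{{\bf a} \in \mathcal{A}(N)} \int_{-U}^{U} \sum_{t_j \leq T} \Big| \sum_n a_n \nu_j(n) n^{i\tau} \Big|^2 d\tau
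\end{equation}
and the \emph{twisted} norm
\begin{equation}
\mathcal{L}_q(\Delta,T,N) = \max_{{\bf a} \in \mathcal{A}(N)} \sum_{|t_j - T| \leq \Delta} \Big| \sum_n a_n \nu_j(n) n^{it_j} \Big|^2.
\end{equation}
Neither depends on the choice of basis. Allowing all unit vectors supported on $[1,2N]$ increases them by a factor $O(\log 2N)$ at most.

For primitive Dirichlet characters of conductor up to $Q$, Gallagher \cite{Gallagher} bounded the analogous hybrid norm by $O(UQ^2+N)$, the size of the family plus the length of the sum. For Maass forms, applying Iwaniec's spectral large sieve \cite{IwLS} to each $\tau$ separately gives
\begin{equation}
\label{eq:Htrivial}
\mathcal{H}_1(U,T,N) \ll U(T^2+N)(NT)^{\varepsilon}.
\end{equation}
Young \cite[Section 1]{YoungInt} raised the problem of replacing $U(T^2+N)$ by $UT^2+N$. He observed that for unrestricted $U$ this would essentially imply the Ramanujan--Petersson conjecture, and he singled out the range $U \leq T$ as a difficult problem in its own right. We know of no earlier improvement on \eqref{eq:Htrivial} by a power in that range.

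The twisted norm was introduced by Deshouillers and Iwaniec \cite{DI} to study $L$-functions at the points $1/2+it_j$ arising in the Phillips--Sarnak theory. Luo \cite{Luo1} found a cancellation between the Eisenstein and Kloosterman terms of the Kuznetsov formula, and used it to prove
\begin{equation}
\label{eq:Luo}
\mathcal{L}_1(T,T,N) \ll (T^2 + T^{3/2}N^{1/2} + N^{5/4})(NT)^{\varepsilon}.
\end{equation}
For shorter windows, the unit-interval large sieve of Luo \cite{Luo2} and Jutila \cite{Jutila} gives
\begin{equation}
\label{eq:Ltrivial}
\mathcal{L}_1(\Delta,T,N) \ll \Delta(T+N)(NT)^{\varepsilon}.
\end{equation}
Qi and Qiao \cite{QQ} recently improved \eqref{eq:Ltrivial} for $T^{1/2} < \Delta \leq T$, and also improved \eqref{eq:Luo}. The middle term of \eqref{eq:Luo} resembles a term that Iwaniec and Li \cite{IL} proved to be present for holomorphic forms on $\Gamma_1(q)$, with $q$ prime. Young \cite[Section 7]{YoungSpecial} pointed out this resemblance and left open whether the same phenomenon occurs for $\mathcal{L}_1$.

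\subsection{Statements of results}
Our first theorem settles the hybrid problem for $U \leq T$. In the three statements below, $C$ is a sufficiently large absolute constant, and all implied constants are absolute.

\begin{theorem}
\label{thm:hybrid}
Let $q, N \geq 1$, $T \geq C$, and $1 \leq U \leq T$. Then
\begin{equation}
\label{eq:hybrid}
\mathcal{H}_q(U,T,N) \asymp UT^2 + \frac{N}{q^2} + \min\Big( \frac{UN}{q},\ T^2 \sqrt{\frac{N}{q}} \Big).
\end{equation}
\end{theorem}

For the full modular group this says
\begin{equation}
\mathcal{H}_1(U,T,N) \asymp
\begin{cases}
UT^2, & N \leq T^2, \\
UN, & T^2 \leq N \leq T^4/U^2, \\
T^2N^{1/2}, \quad & T^4/U^2 \leq N \leq T^4, \\
N, & T^4 \leq N.
\end{cases}
\end{equation}
Thus the analog of Gallagher's bound is true for $N \geq T^4$, where it saves a full factor $U$ over \eqref{eq:Htrivial}. It is false as soon as $U$, $N/T^2$ and $T^4/N$ all tend to infinity. For example, $\mathcal{H}_1(T,T,T^3)$ has order $T^{7/2}$ rather than $T^3$. When $T$ is bounded, \eqref{eq:hybrid} becomes $1 + (N/q)^{1/2} + N/q^2$, which exhibits the Iwaniec--Li phenomenon for Maass forms of arbitrary level.

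\begin{theorem}
\label{thm:twisted}
Let $q, N \geq 1$ and $C \leq \Delta \leq T$, and put
\begin{equation}
\label{eq:twisted}
R = \Delta T + \frac{N}{q^2} + \min\Big( \frac{\Delta N}{q},\ T \sqrt{\frac{\Delta N}{q}} \Big).
\end{equation}
Then $R/\log 2q \ll \mathcal{L}_q(\Delta,T,N) \ll R$. In particular,
\begin{equation}
\mathcal{L}_1(T,T,N) \asymp T^2 + T^{3/2}N^{1/2} + N.
\end{equation}
\end{theorem}

So the middle term of \eqref{eq:Luo} is attained, and the correct last term is $N$. For shorter windows, \eqref{eq:Ltrivial} is essentially sharp up to $N = T^2/\Delta$ and is improved beyond that point. Our upper bound may agree with that of \cite{QQ}, up to $(NT)^{\varepsilon}$, in part of their range. To our knowledge the improvement for $\Delta \leq T^{1/2}$ and the matching lower bound are new.

The upper bounds in both theorems hold with $C=1$. Their proof also gives a large sieve inequality for short intervals.

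\begin{corollary}
\label{coro:short}
Let $q=1$, $N,T \geq 1$, and $N/T \leq L \leq N$. For every ${\bf a}$,
\begin{equation}
\sum_{t_j \leq T} \Big| \sum_{N \leq n \leq N+L} a_n \nu_j(n) \Big|^2 \ll \Big( T^2 + L + \min\Big(N, \frac{T^2L}{\sqrt{N}}\Big) \Big) |{\bf a}|^2.
\end{equation}
\end{corollary}

\subsection{Lower bounds}
The last terms of \eqref{eq:hybrid} and \eqref{eq:twisted} come from vectors that correlate with the whole family at once. Here is a heuristic explanation, for $q=1$ and $N \geq T^4/U^2$. Take $a_n = e(2\sqrt{n})$ on $[N, N+N/U]$, where $n^{i\tau}$ is nearly constant. After Voronoi summation only the first dual term survives, so the inner sum has size $|\nu_j(1)| N^{3/4}/U$ for every $j$ and $\tau$. Squaring, summing over the family, and dividing by $|{\bf a}|^2$ gives $T^2N^{1/2}$. For a fixed form this resonance is well known; see \cite[Appendix C]{ILS} and \cite{EK}.

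For the twisted norm we multiply a suitable oscillating function by a Kloosterman sum, on the model of the special vectors of Iwaniec and Li \cite{IL}. The proofs, which are uniform in $t_j$ and need no stationary phase analysis, are in Section \ref{section:lower}.

\subsection{Sketch of proof of the upper bounds}
Take $q=1$. By duality and the Kirillov model, each norm is controlled by $N$ times the mean square of one cuspidal function $\Phi$ on $SL_2(\mz) \backslash SL_2(\mr)$, of bounded $L^2$-norm, along the closed horocycle of length $N$. In the two directions transverse to the horocycle, $|\Phi|$ varies on scales $1/U$ and $1/B$. Here $B = T^2$ for the hybrid norm, while $(U,B) = (\Delta,T)$ for the twisted norm. We thicken the horocycle to a tube of these dimensions. The norm is then at most about $UB$ times the multiplicity with which the tube covers the quotient.

This multiplicity counts primitive points of a unimodular lattice in a rectangle with sides about $\sqrt{N}/U$ and $\sqrt{N}/B$. If the points are not collinear, there are $O(1+N/(UB))$ of them, which gives the expected bound $UB+N$. Collinear points can be more numerous when their line has a short direction vector. However, a very short lattice vector corresponds to a closed unipotent orbit along which $\Phi$ hardly varies, and $\Phi$ has mean zero on that orbit. So $\Phi$ is small in that case. The shortest vectors not excluded in this way account for the last terms of \eqref{eq:hybrid} and \eqref{eq:twisted}.

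Bounding Fourier coefficients by a covering multiplicity is classical; see \cite[Theorem 3.2]{IwBook}, and \cite{Duke} for a large sieve of this kind. Bernstein and Reznikov \cite{BR} bound automorphic periods using test vectors, and our use of the Kirillov model follows \cite{BM, BH}. The additional ingredient here is the treatment of collinear points by cuspidality, which takes the place of Luo's Eisenstein--Kloosterman cancellation.

\subsection{Remarks on possible extensions}
We do not determine $\mathcal{H}_q$ for $U>T$, and our results have no bearing on the Ramanujan--Petersson conjecture. In that range the tube would have to shrink with $U$, and it would no longer distinguish $t_j \leq T$ from $t_j \leq U$. The factor $\log 2q$ in Theorem \ref{thm:twisted} arises only from finding a modulus of prescribed size coprime to $q$. We do not know whether it is necessary.

\section{Preliminaries}
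\subsection{The Kirillov model}
Let $G = SL_2(\mr)$ and $\Gamma = \pm\Gamma_1(q)$, and put
\[
\sn(x) = \smat{1}{x}{0}{1}, \qquad \sa(y) = \smat{y^{1/2}}{0}{0}{y^{-1/2}}, \qquad \overline{\sn}(z) = \smat{1}{0}{z}{1}, \qquad w = \smat{0}{-1}{1}{0}.
\]
Define $E,H,F$ in the Lie algebra by $\sn(x) = \exp(xE)$, $\sa(e^s) = \exp(sH)$ and $\overline{\sn}(z) = \exp(zF)$. They act on functions on $\Gamma \backslash G$ by differentiating right translation.

For real $t_j$, let $\pi_j$ be the space of smooth vectors in the irreducible subrepresentation of $L^2(\Gamma \backslash G)$ generated by $u_j$. These spaces are mutually orthogonal and consist of cuspidal functions. For a function $W$ on $\mr^{\times}$, set $\|W\|^2 = \int |W(y)|^2 dy/|y|$. The following is standard; see \cite[Section 2]{BH} or \cite{BM}. It rests only on the representation theory of $G$, so the level plays no role.

\begin{proposition}[Kirillov model]
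\label{prop:Kirillov}
There is a normalization of Haar measure on $G$, independent of $q$ and $j$, with the following property. Each $\phi \in \pi_j$ has an expansion
\begin{equation}
\label{eq:Kirillov}
\phi(\sn(x)\sa(y)) = \sum_{n \neq 0} \frac{\nu_j(n)}{\sqrt{|n|}} W_{\phi}(ny) e(nx),
\end{equation}
where $\phi \mapsto W_{\phi}$ is linear, satisfies $\|\phi\| = \|W_{\phi}\|$, and has image containing $C_c^{\infty}(\mr^{\times})$. The resulting action of $G$ on the functions $W_{\phi}$ depends only on $t = t_j$, and in it
\begin{equation}
\label{eq:EHF}
E = 2\pi i y, \qquad H = y\frac{d}{dy}, \qquad F = \frac{P_t}{2\pi i}, \qquad \text{where} \quad P_t = -\frac1y \Big( \big(H - \tfrac12\big)^2 + t^2 \Big).
\end{equation}
\end{proposition}

The normalization is uniform because $u_j$ corresponds to $(|y|\cosh \pi t)^{1/2} K_{it}(2\pi|y|)$, whose squared norm is $\pi/4$ for every real $t$. The formula for $F$ expresses that the Casimir element $H^2-H+EF$ acts by $-(1/4+t^2)$.

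\subsection{A summation formula}
Let $W^*$ be the image of $W$ under the action of $w$; it depends on $t$. Since this action is unitary and $w^{-1}Ew = -F$, we have
\begin{equation}
\label{eq:star}
\|W^*\| = \|W\|, \qquad (P_tW)^*(y) = 4\pi^2 y\, W^*(y).
\end{equation}
We need the following form of the Voronoi formula, in which $S(m,n;c)$ is the Kloosterman sum.

\begin{lemma}
\label{lemma:Voronoi}
Let $c \geq 1$ be coprime to $q$. There is an orthonormal basis $(u_j^*)$, with the same parameters $t_j$ and with coefficients $\nu_j^*(m)$, such that for real $t_j$, $W \in C_c^{\infty}(0,\infty)$ and $x>0$,
\begin{equation}
\label{eq:Voronoi}
\sum_{n \geq 1} \frac{\nu_j(n)}{\sqrt{n}} W\Big(\frac{n}{x}\Big) S(n,\overline{q};c) = \sum_{m \neq 0} \frac{\nu_j^*(m)}{\sqrt{|m|}} W^*\Big(\frac{mx}{qc^2}\Big) S(m-1,0;c).
\end{equation}
\end{lemma}

\begin{proof}
Given $r$ coprime to $c$, choose $b,d$ with $cd - qrb = 1$. Put $\gamma = \smat{d}{r}{qb}{c} \in \Gamma_0(q)$ and $\sigma = \gamma w \sa(q)$. Then $\sigma$ normalizes $\Gamma$, and the coset $\Gamma\sigma$ is determined by $c$ modulo $q$. Hence $u_j^*(z) = u_j(\sigma z)$ is an orthonormal basis that does not depend on $r$. Matrix multiplication shows that
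\[
\sn(r/c)\,\sa(1/x) = \sigma\, \sn(b/c)\, \sa\big(x/(qc^2)\big)\, w^{-1}.
\]
Let $\phi \in \pi_j$ correspond to $W$. As $w^{-1} = -w$, the function $g \mapsto \phi(\sigma g w^{-1})$ lies in the representation generated by $u_j^*$ and corresponds there to $W^*$. Now \eqref{eq:Kirillov} gives
\[
\sum_{n \geq 1} \frac{\nu_j(n)}{\sqrt{n}} W\Big(\frac{n}{x}\Big) e\Big(\frac{rn}{c}\Big) = \sum_{m \neq 0} \frac{\nu_j^*(m)}{\sqrt{|m|}} W^*\Big(\frac{mx}{qc^2}\Big) e\Big(\frac{bm}{c}\Big).
\]
Multiply by $e(-b/c) = e(\overline{qr}/c)$ and sum over the reduced residues $r$.
\end{proof}

\section{Structural steps}
All of our upper bounds follow from one estimate on closed horocycles.

\begin{proposition}
\label{prop:horocycle}
Let $N,U,B \geq 1$ and $\tau_0 \in \mr$, and put $A = U+|\tau_0|$. Let $\Phi$ be a finite sum of vectors from the spaces $\pi_j$. Suppose that
\begin{equation}
\label{eq:hypothesis}
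\|X_1 \cdots X_k \Phi\| \leq 1 \quad \text{for all } 0 \leq k \leq 3 \text{ and } X_1, \dots, X_k \in \Big\{ E,\ \frac{H-i\tau_0}{U},\ \frac{F}{B} \Big\}.
\end{equation}
Then
\begin{equation}
\label{eq:horocycle}
N \int_0^1 |\Phi(\sn(x)\sa(1/N))|^2 dx \ll UB + \frac{N}{q^2} + \min\Big( \frac{UN}{q},\ \big(B + \sqrt{ABU}\big)\sqrt{\frac{N}{q}} \Big).
\end{equation}
\end{proposition}

We keep this notation throughout the section.

\subsection{Thickening the horocycle}
Put $g(x,z,s) = \sn(x)\sa(1/N)\overline{\sn}(z)\sa(e^s)$. This parametrization is injective. Define
\[
\mathcal{T} = \{ g(x,z,s) : 0 \leq x < 1,\ 0 \leq z \leq B^{-1},\ 0 \leq s \leq U^{-1} \}, \qquad m(g) = \#\{\gamma \in \Gamma : \gamma g \in \mathcal{T}\}.
\]

\begin{lemma}
\label{lemma:thicken}
The left side of \eqref{eq:horocycle} is
\[
\ll UB \sum_{\Psi} \int_{\Gamma \backslash G} m(g) |\Psi(g)|^2 dg,
\]
where $\Psi$ runs over the four functions $(F/B)^{\alpha} ((H-i\tau_0)/U)^{\beta} \Phi$ with $\alpha, \beta \in \{0,1\}$.
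\end{lemma}

\begin{proof}
Fix $x$ and let $f(z,s) = e^{-i\tau_0 s}\Phi(g(x,z,s))$. Since $\overline{\sn}(z)\sa(e^s) = \sa(e^s)\overline{\sn}(e^sz)$, we have
\[
\partial_z^{\alpha} \partial_s^{\beta} f = e^{(\alpha - i\tau_0)s} \big(F^{\alpha}(H-i\tau_0)^{\beta}\Phi\big)(g(x,z,s)).
\]
Applying the elementary inequality $|f(0)|^2 \leq 2\ell^{-1}\int_0^{\ell} (|f|^2 + \ell^2|f'|^2)$ in each variable gives
\[
|\Phi(\sn(x)\sa(1/N))|^2 \ll UB \sum_{\Psi} \int_0^{1/U} \int_0^{1/B} |\Psi(g(x,z,s))|^2 dz\,ds.
\]
In the coordinates $\sn(x)\overline{\sn}(z)\sa(e^s)$, Haar measure is a constant multiple of $dx\,dz\,ds$. Because $\sn(x)\sa(1/N) = \sa(1/N)\sn(Nx)$, it is the same multiple of $N\,dx\,dz\,ds$ in the coordinates $g(x,z,s)$. It remains to integrate over $x$ and use $\int_{\mathcal{T}} |\Psi|^2 = \int_{\Gamma \backslash G} m|\Psi|^2$.
\end{proof}

\subsection{Counting lattice points}
For a row vector $v = (v_1,v_2)$ and for $g \in G$, set
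\begin{equation}
\eta(v) = q\big(Bv_1^2 + A|v_1v_2| + v_2^2\big), \qquad \eta_{\min}(g) = \min\{ \eta(v) : v \in \mz^2 g \text{ primitive} \}.
\end{equation}

\begin{lemma}
\label{lemma:count}
For every $g \in G$ we have both
\begin{equation}
\label{eq:count1}
m(g) \ll 1 + \frac{N}{qB}
\end{equation}
and
\begin{equation}
\label{eq:count2}
m(g) \ll 1 + \frac{N}{q^2UB} + \frac{K}{\eta_{\min}(g)^{1/2}}, \qquad \text{where} \quad K = \frac{B+\sqrt{ABU}}{UB}\sqrt{\frac{N}{q}}.
\end{equation}
\end{lemma}

\begin{proof}
The bottom row of $g(x,z,s)$ is $\sqrt{N}(ze^{s/2}, e^{-s/2})$. It lies in the rectangle
\[
\mathcal{R} = \Big[0, \frac{2\sqrt{N}}{B}\Big] \times \Big[\sqrt{N} - \frac{\sqrt{N}}{2U}, \sqrt{N}\Big].
\]
Two elements of $\Gamma$ with the same bottom row differ on the left by $\sn(k)$ with $k \in \mz$. Since $0 \leq x < 1$ on $\mathcal{T}$, the matrices $\gamma g$ counted by $m(g)$ have distinct bottom rows. The bottom row of $\gamma$ is primitive and congruent to $\pm(0,1)$ modulo $q$. So it suffices to bound the size of a set $\mathcal{P} \subset \mathcal{R}$ of primitive vectors of the unimodular lattice $\Lambda = \mz^2g$, all lying in one coset of $q\Lambda$.

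Distinct elements of $\mathcal{P}$ are not proportional, so their determinant is a nonzero multiple of $q$. The ratios $p_1/p_2$ with $(p_1,p_2) \in \mathcal{P}$ are therefore at least $q/N$ apart. They lie in $[0,4/B]$, which proves \eqref{eq:count1}.

Suppose that $\mathcal{P}$ is not contained in a line. Triangulate its convex hull using every point of $\mathcal{P}$ as a vertex. There are at least $|\mathcal{P}|-2$ triangles, each of area at least $q^2/2$. Hence $|\mathcal{P}| \leq 2 + 2N/(q^2UB)$.

Suppose instead that $\mathcal{P}$ consists of $k+1 \geq 2$ points on a line, and let $v \in \Lambda$ be a primitive vector parallel to it. The points differ by integer multiples of $qv$, so $kq|v_1| \leq 2\sqrt{N}/B$ and $kq|v_2| \leq \sqrt{N}/U$. Using $A \geq U$, we obtain
\[
\eta_{\min}(g) \leq \eta(v) \ll \frac{N}{qk^2}\Big( \frac1B + \frac{A}{UB} + \frac{1}{U^2} \Big) \ll \frac{K^2}{k^2}.
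\]
This proves \eqref{eq:count2}.
\end{proof}

\subsection{Using cuspidality}
\begin{lemma}
\label{lemma:cusp}
If $\Psi$ is a finite sum of vectors from the spaces $\pi_j$, then
\[
\int_{\Gamma \backslash G} \frac{|\Psi(g)|^2}{\eta_{\min}(g)^{1/2}} dg \ll \|\Psi\|^2 + \|E\Psi\|^2 + A^{-2}\|H\Psi\|^2 + B^{-2}\|F\Psi\|^2.
\]
\end{lemma}

\begin{proof}
Write $\mathcal{D} = |E\Psi|^2 + A^{-2}|H\Psi|^2 + B^{-2}|F\Psi|^2$. By a dyadic decomposition it is enough to show that
\begin{equation}
\label{eq:Poincare}
\int_{\eta_{\min}(g) \leq \delta} |\Psi(g)|^2 dg \ll \delta^2 \int_{\Gamma \backslash G} \mathcal{D}(g)\, dg \qquad (0 < \delta \leq 1/4).
\end{equation}
A vector with $\eta(v) \leq 1/4$ has Euclidean length at most $1/2$. A unimodular lattice thus contains at most one such primitive vector, up to sign. Consequently the subset of $\Gamma \backslash G$ on the left of \eqref{eq:Poincare} is the disjoint union of the sets
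\[
\Omega_r = \Gamma_r \backslash \{ g \in G : \eta(rg) \leq \delta \},
\]
where $r$ runs over representatives for the $\Gamma$-orbits of primitive vectors in $\mz^2$, and $\Gamma_r$ is the stabilizer of $\{\pm r\}$.

Write $r = (0,1)\sigma$ with $\sigma \in SL_2(\mz)$, and put $\sn_r(x) = \sigma^{-1}\sn(qx)\sigma$. These matrices fix $r$ and commute with $\Gamma_r$, so left multiplication by them preserves $\Omega_r$ and its measure. Also $\sn_r(1) \in \Gamma(q) \subset \Gamma$. Hence $x \mapsto \Psi(\sn_r(x)g)$ has period $1$, and it has mean zero because $\Psi$ is cuspidal. Its derivative is $(Y\Psi)(\sn_r(x)g)$, where, with $v = rg$,
\[
Y = q(\sigma g)^{-1}E(\sigma g) = q\big(v_2^2E + 2v_1v_2H - v_1^2F\big).
\]
For $\eta(v) \leq \delta$ it follows that
\[
|\Psi(g)|^2 \leq \int_0^1 |(Y\Psi)(\sn_r(x)g)|^2 dx \ll \delta^2 \int_0^1 \mathcal{D}(\sn_r(x)g)\,dx.
\]
Integrating over $\Omega_r$ and summing over $r$ gives \eqref{eq:Poincare}.
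\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:horocycle}]
By \eqref{eq:hypothesis}, each $\Psi$ in Lemma \ref{lemma:thicken} satisfies $\|\Psi\| \leq 1$, $\|E\Psi\| \leq 1$, $\|H\Psi\| \leq A$ and $\|F\Psi\| \leq B$. Inserting \eqref{eq:count1} into Lemma \ref{lemma:thicken} gives the bound $UB + UN/q$. Inserting \eqref{eq:count2} and applying Lemma \ref{lemma:cusp} gives the bound $UB + N/q^2 + UBK$. Together these imply \eqref{eq:horocycle}.
\end{proof}

\section{Completing the proofs of the upper bounds}
\label{section:upper}
Fix $\psi \in C_c^{\infty}(1/2,3)$ equal to $1$ on $[1,2]$. The claimed bounds increase with $N$, so we may suppose that ${\bf a}$ is supported on $[N,2N]$. In each case we choose functions $W_j$, let $\phi_j \in \pi_j$ correspond to $W_j$, and take $\Phi = \sum_j \phi_j$. Since the $\pi_j$ are orthogonal, \eqref{eq:hypothesis} can be checked one $j$ at a time. By rescaling $\Phi$, it suffices to check it up to a constant.

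\subsection{The hybrid norm}
Let $1 \leq U \leq T$. By duality we must bound $\sum_{N \leq n \leq 2N} |b_n|^2$, where
\[
b_n = \sum_{t_j \leq T} \nu_j(n) \int_{-U}^{U} x_j(\tau) n^{i\tau} d\tau, \qquad \sum_j \|x_j\|_2^2 = 1.
\]
Take
\[
W_j(y) = y^{1/2}\psi(y) f_j(\log y), \qquad f_j(s) = \int_{-U}^{U} x_j(\tau) N^{i\tau} e^{i\tau s} d\tau.
\]
Then $\Phi(\sn(x)\sa(1/N)) = N^{-1/2}\sum_{n \geq 1} \psi(n/N) b_n e(nx)$ by \eqref{eq:Kirillov}, so
\begin{equation}
\label{eq:Parseval}
\sum_{N \leq n \leq 2N} |b_n|^2 \leq N\int_0^1 |\Phi(\sn(x)\sa(1/N))|^2 dx.
\end{equation}

Since $U \leq T$ and $t_j \leq T$, \eqref{eq:EHF} shows that a product of at most three of $E$, $H/U$, $F/T^2$ sends $W_j$ to $\sum_{k \leq 6} \psi_k(y) U^{-k} f_j^{(k)}(\log y)$, with uniformly bounded functions $\psi_k$ supported on $[1/2,3]$. Plancherel's theorem gives $\|f_j^{(k)}\|_2 \ll U^k\|x_j\|_2$. Thus Proposition \ref{prop:horocycle} applies with $\tau_0 = 0$, $A = U$ and $B = T^2$. As $B + \sqrt{ABU} \leq 2T^2$, we obtain the upper bound in Theorem \ref{thm:hybrid}. \qed

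\subsection{Proof of Corollary \ref{coro:short}}
Now $b_n = \sum_{t_j \leq T} x_j \nu_j(n)$ with $\sum_j |x_j|^2 = 1$. Put $U = N/L \in [1,T]$ and $W_j(y) = x_j (Uy)^{1/2} \psi(1+U(y-1))$. Proposition \ref{prop:horocycle} applies with the same parameters as above, and the left side of \eqref{eq:horocycle} is at least $U\sum_{N \leq n \leq N+L} |b_n|^2$. Dividing by $U$ gives the dual form of the corollary. \qed

\subsection{The twisted norm}
Let $1 \leq \Delta \leq T$. Here $b_n = \sum_{|t_j-T| \leq \Delta} x_j\nu_j(n)n^{it_j}$ with $\sum_j |x_j|^2 = 1$. We take $W_j(y) = x_jN^{it_j}y^{1/2+it_j}\psi(y)$, so that \eqref{eq:Parseval} holds again. On functions $y^{1/2+it}f(y)$, the operators $E$, $H-iT$ and $F$ replace $f$ by
\[
2\pi i yf, \qquad \big(H + \tfrac12 + i(t-T)\big)f, \qquad \frac{i}{2\pi y}(H^2 + 2itH)f,
\]
respectively. For $|t-T| \leq \Delta$ and $y \in [1/2,3]$, the coefficients of these three operators, and their derivatives, are $O(1)$, $O(\Delta)$ and $O(T)$. So Proposition \ref{prop:horocycle} applies with $\tau_0 = T$, $U = \Delta$ and $B = T$. As $B + \sqrt{ABU} \ll T\sqrt{\Delta}$, we obtain the upper bound in Theorem \ref{thm:twisted}. \qed

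\medskip
Choosing ${\bf a}$ supported at one point, we deduce for later use that
\begin{equation}
\label{eq:single}
\sum_{|t_j - T| \leq \Delta} |\nu_j(m)|^2 \ll \Delta(T+|m|) \qquad (1 \leq \Delta \leq T,\ m \neq 0)
\end{equation}
for every orthonormal basis. For negative $m$, apply the theorem to the basis $u_j(-\overline{z})$.

\section{Lower bounds}
\label{section:lower}
We treat the three terms of \eqref{eq:hybrid} and \eqref{eq:twisted} in turn.

\subsection{The size of the family}
The following is a routine consequence of the Kuznetsov formula. We include the proof because we need uniformity in $q$.

\begin{lemma}
\label{lemma:first}
There is an absolute constant $C_0 \geq 1$ such that, for $C_0 \leq \Delta \leq T$ and every orthonormal basis,
\[
\sum_{T \leq t_j \leq T+\Delta} |\nu_j(1)|^2 \gg \Delta T.
\]
\end{lemma}

\begin{proof}
For $\tau \geq 1$ let $h_{\tau}(t) = \tau^{-2}(t^2+\frac14)(e^{-(t-\tau)^2} + e^{-(t+\tau)^2})$. In our normalization, the Kuznetsov formula for $\Gamma$ \cite[Theorem 9.3]{IwBook} reads
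\begin{multline}
\label{eq:Kuznetsov}
\sum_j h_{\tau}(t_j)|\nu_j(1)|^2 + \frac1\pi \int_{\mr} h_{\tau}(t) \sum_{\mathfrak{c}} |\varphi_{\mathfrak{c}}(\tfrac12+it)|^2 dt \\
= \frac{1}{\pi^2}\int_{\mr} t\tanh(\pi t)h_{\tau}(t)dt + \frac{2i}{\pi}\sum_{c \geq 1} \frac{S_{\Gamma}(1,1;c)}{c} \int_{\mr} J_{2it}\Big(\frac{4\pi}{c}\Big)\frac{t h_{\tau}(t)}{\cosh \pi t}dt.
\end{multline}
The first sum includes any exceptional eigenvalues. The Kloosterman sums of $\Gamma$ satisfy $|S_{\Gamma}(1,1;c)| \leq c$. A cusp $\mathfrak{c}$, of width $w_{\mathfrak{c}}$, corresponds to a $\Gamma$-orbit $O_{\mathfrak{c}}$ of primitive row vectors, and $\varphi_{\mathfrak{c}}$ is the continuation of
\[
\varphi_{\mathfrak{c}}(s) = w_{\mathfrak{c}}^{-s} \sum_{c \geq 1} c^{-2s} \sum_{\substack{d \bmod c \\ (c,d) \in O_{\mathfrak{c}}}} e(d/c).
\]

Move the last integral in \eqref{eq:Kuznetsov} to $\mathrm{Im}(t) = -1$. No pole is crossed, since $h_{\tau}(-i/2) = 0$. The power series of the Bessel function and Stirling's formula then show that this integral is $O(c^{-2})$. So the right side of \eqref{eq:Kuznetsov} is a term of order $\tau$, plus $O(1)$.

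Next we bound the Eisenstein term. A $\Gamma_1(q)$-orbit of primitive vectors is given by conditions $c \equiv \ell k_0 \pmod{q}$ and $d \equiv d_0 \pmod{\ell}$, where $\ell \mid q$, and $k_0$, $d_0$ are reduced residues modulo $q/\ell$ and $\ell$ (see \cite[Proposition 3.8.3]{DS}). Each $O_{\mathfrak{c}}$ is a union of at most two such orbits, and $w_{\mathfrak{c}} \geq q/(2\ell)$. For $c = \ell k$, the sum of $e(d/c)$ over reduced $d \equiv d_0 \pmod{\ell}$ is $\mu(k)e(d_0\overline{k}/\ell)$ if $(k,\ell)=1$, and vanishes otherwise. The orbit therefore contributes to $\varphi_{\mathfrak{c}}(s)$ the amount
\[
w_{\mathfrak{c}}^{-s}\ell^{-2s} \sum_{\substack{r \in (\mz/q\mz)^{\times} \\ r \equiv k_0 \bmod q/\ell}} e(d_0\overline{r}/\ell) M_r(s), \qquad M_r(s) = \frac{1}{\varphi(q)}\sum_{\chi \bmod q} \frac{\overline{\chi}(r)}{L(2s,\chi)}.
\]
Let $s = \frac12+it$ with $|t| \geq 2$. Then $1/L(2s,\chi) \ll \log^2(q|t|)$ by \cite[Theorems 6.7 and 11.4]{MV}, so $\sum_r |M_r(s)|^2 \ll \log^4(q|t|)$. Now square, and sum over $k_0$ and over all $d_0$ modulo $\ell$. Only the pairs $r \equiv r'$ modulo $\mathrm{lcm}(\ell, q/\ell)$ remain, and each $r$ has at most $(\ell,q/\ell) \leq q^{1/2}$ partners $r'$. Hence
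\[
\sum_{\mathfrak{c}} |\varphi_{\mathfrak{c}}(\tfrac12+it)|^2 \ll \sum_{\ell \mid q} \frac{(\ell,q/\ell)}{q}\log^4(q|t|) \ll \log^4|t|.
\]

The function $h_1$ is nonnegative on $\mr \cup [-i/2,i/2]$, and $|h_{\tau}| \ll h_1$ on $[-2,2] \cup [-i/2,i/2]$. So the case $\tau=1$ of \eqref{eq:Kuznetsov} shows that spectral parameters in the latter set contribute $O(1)$ for every $\tau$. The rest of the Eisenstein term is $O(\log^4 2\tau)$. By \eqref{eq:single}, the cusp forms with $t_j \geq 2$ and $|t_j-\tau|>D$ contribute $O(\tau e^{-D})$. Fixing $D$ large enough, we conclude that $\sum_{|t_j-\tau| \leq D} |\nu_j(1)|^2 \gg \tau$ for all $\tau$ exceeding an absolute constant. The lemma follows on summing over disjoint subintervals of $[T,T+\Delta]$.
\end{proof}

Taking ${\bf a}$ supported at $n=1$ now gives
\begin{equation}
\label{eq:lower1}
\mathcal{H}_q(U,T,N) \gg UT^2, \qquad \mathcal{L}_q(\Delta,T,N) \gg \Delta T.
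\end{equation}
For the hybrid norm we use the window $[T/2,T]$, here and below.

\subsection{The length of the sum}
We show that both norms are $\gg N/q^2$ when $N \geq T^2$. This is all we need, because for $N \leq T^2$ the term $N/q^2$ is dominated by the other terms of \eqref{eq:hybrid} and of \eqref{eq:twisted}.

By Lemma \ref{lemma:first} with $q=1$, the window contains the parameter $t$ of a Hecke--Maass form $u$ of level one. Normalize $u$ on $SL_2(\mz) \backslash \mathbb{H}$, and call its coefficients $\nu(n)$. By Rankin--Selberg theory,
\[
\sum_{n \geq 1} \frac{|\nu(n)|^2}{n^s} = |\nu(1)|^2\, \frac{\zeta(s)L(s,\mathrm{sym}^2u)}{\zeta(2s)}
\]
has at $s=1$ a positive residue independent of $u$. Insert a smooth weight and move the contour to $\mathrm{Re}(s) = 2/3$. The convexity bound and $|\nu(1)|^2 \ll T^{\varepsilon}$ \cite{HL} give an error $O(N^{2/3}T^{1/3+\varepsilon})$. As $T$ is large and $N \geq T^2$, this shows $\sum_{N \leq n \leq 2N}|\nu(n)|^2 \gg N$.

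The index of $\Gamma$ in $SL_2(\mz)$ is at most $q^2$, so we may choose a basis containing $\kappa u$ with $\kappa \geq 1/q$. For $\mathcal{L}_q$, take $a_n$ proportional to $\overline{\nu(n)}n^{-it}$ on $[N,2N]$. For $\mathcal{H}_q$, take $a_n$ proportional to $\overline{\nu(n)}$ and keep only $|\tau| \leq 1$, where $\mathrm{Re}\,(n/N)^{i\tau} \geq 1/2$. In each case this one form contributes $\gg N/q^2$.

\subsection{A resonance lemma}
By \eqref{eq:star}, if $W$ is close to an eigenfunction of $P_t$, then $W^*$ is concentrated near one point. This lets us isolate the term $m=1$ in \eqref{eq:Voronoi}.

\begin{lemma}
\label{lemma:resonance}
There is an absolute constant $V_0 \geq 50$ with the following property. Let $C_0 \leq \Delta \leq T$, $(c,q)=1$, $M \geq 1$ and $V \geq V_0$, and put
\[
Z = \frac{5\pi^2M}{qc^2}, \qquad J = \Big\{ x : \Big|\frac{4x}{5M}-1\Big| \leq \frac2V \Big\}.
\]
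Suppose that for each $j$ with $T \leq t_j \leq T+\Delta$ we are given $W_j \in C_c^{\infty}(1,5/4)$ satisfying
\begin{equation}
\label{eq:quasimode}
\|W_j\| = 1, \qquad \|(P_{t_j}-Z)^2W_j\| \leq (Z/V)^2.
\end{equation}
Then
\begin{equation}
\label{eq:resonance}
\int_J \sum_{T \leq t_j \leq T+\Delta} \Big| \sum_{M \leq n \leq 2M} \frac{\nu_j(n)}{\sqrt{n}} W_j\Big(\frac nx\Big) S(n,\overline{q};c) \Big|^2 \frac{dx}{x} \gg \varphi(c)^2\Delta T.
\end{equation}
\end{lemma}

\begin{proof}
We have $J \subset [1.2M,1.3M]$, so the restriction on $n$ is redundant and we may apply Lemma \ref{lemma:Voronoi}. By \eqref{eq:star} and \eqref{eq:quasimode},
\begin{equation}
\label{eq:concentration}
\|W_j^*\| = 1, \qquad \int_{\mr^{\times}} \Big|\frac{4\pi^2y}{Z}-1\Big|^4 |W_j^*(y)|^2 \frac{dy}{|y|} \leq V^{-4}.
\end{equation}
Put $I_j(m) = \int_J |W_j^*(mx/(qc^2))|^2 dx/x$. At $y = mx/(qc^2)$ we have $4\pi^2y/Z = 4mx/(5M)$. Hence \eqref{eq:concentration} gives $I_j(1) \geq 15/16$. For $m \neq 0,1$ and $x \in J$ we have $|4mx/(5M)-1| \geq |m|/4$, so \eqref{eq:concentration} also gives $I_j(m) \ll (V|m|)^{-4}$.

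Regard each term on the right of \eqref{eq:Voronoi} as a function of $(j,x)$, and measure it in the $L^2$-norm appearing in \eqref{eq:resonance}. We have $|S(m-1,0;c)| \leq \varphi(c)$, with equality at $m=1$. By Lemma \ref{lemma:first}, applied to the basis $(u_j^*)$, the term $m=1$ has norm $\gg \varphi(c)(\Delta T)^{1/2}$. By \eqref{eq:single}, each other term has norm $O(\varphi(c)(\Delta T)^{1/2}(V|m|)^{-2})$. The triangle inequality now proves \eqref{eq:resonance}, provided $V_0$ is large enough.
\end{proof}

To verify \eqref{eq:quasimode} we use one identity. Suppose $W(y) = y^{1/2}e^{i\vartheta(y)}f(y)$ on $y>0$, with $\vartheta$ real, and put $\xi = y\vartheta'(y)$. Then $\|W\|^2 = \int |f|^2dy$, and \eqref{eq:EHF} gives $(P_t-Z)W = y^{1/2}e^{i\vartheta}Qf$, where
\begin{equation}
\label{eq:Q}
Q = \frac1y\Big( \xi^2 - t^2 - Zy - iy\xi' - 2i\xi H - H^2 \Big).
\end{equation}
We also fix $\psi_0 \in C_c^{\infty}(0,1/4)$ with $\int|\psi_0|^2 = 1$, and note that $\int_J dx/x \asymp 1/V$.

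\subsection{Proof of Theorem \ref{thm:hybrid}}
It remains to produce the last term of \eqref{eq:hybrid}. Take $c=1$ and $M=N$, so that $Z \asymp N/q$. For $|\tau| \leq U$, let $W_{\tau} = y^{1/2}e^{i\vartheta}f$ with
\[
\vartheta(y) = 2\sqrt{Zy}, \qquad f(y) = U^{1/2}y^{i\tau}\psi_0(U(y-1)).
\]
Here $\xi^2 = Zy$, so these two terms cancel in \eqref{eq:Q}. The function $f$ is supported on an interval of length at most $1/U$, on which $H^kf \ll_k U^{k+1/2}$ and $H^k\xi \ll_k \sqrt{Z}$. As $U \leq T$, there is an absolute constant $C_1$ such that
\[
\|(P_t-Z)^2W_{\tau}\| \leq C_1^2\big(T^2+U\sqrt{Z}\big)^2 \qquad (0 \leq t \leq T).
\]
Thus \eqref{eq:quasimode} holds with $V = Z/(C_1(T^2+U\sqrt{Z}))$, and
\begin{equation}
\label{eq:UVT}
UT^2V \asymp \min\Big( \frac{UN}{q},\ T^2\sqrt{\frac{N}{q}} \Big).
\end{equation}

If $V<V_0$, then \eqref{eq:UVT} is $O(UT^2)$ and \eqref{eq:lower1} suffices. Otherwise, apply Lemma \ref{lemma:resonance} on the window $[T/2,T]$ with every $W_j$ equal to $W_{\tau}$, and integrate over $\tau$. We find an $x \in J$ such that the sequence
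\[
a_n = (U/x)^{1/2}e^{i\vartheta(n/x)}\psi_0\big(U(n/x-1)\big),
\]
which is supported on $[N,2N]$, satisfies
\[
\int_{-U}^{U}\sum_{t_j \leq T}\Big|\sum_n a_n\nu_j(n)n^{i\tau}\Big|^2d\tau \gg UT^2V.
\]
The condition $V \geq V_0$ implies $N \gg U$, so $|{\bf a}|^2 \ll (U/N)(1+N/U) \ll 1$. In view of \eqref{eq:UVT}, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:twisted}}
Again only the last term of \eqref{eq:twisted} remains. Dividing $\Delta$ by a constant does not increase $\mathcal{L}_q$ and does not change the order of $R$. Since $C$ is large, we may therefore assume that $\Delta \geq C_0$ and that $T/\Delta$ exceeds a suitable absolute constant.

Let $X = (\Delta N/(qT^2))^{1/2}$. The term we want equals $\Delta N/q$ if $X \leq 1$, and $T^2X$ if $X>1$. In the first case take $c=1$ and $M=N$. In the second case choose $c \leq X$ coprime to $q$ with $\varphi(c) \gg X/\log 2q$, and take $M = qc^2T^2/\Delta \leq N$. Such a $c$ exists. Indeed, if $X/\log 2q$ is large, then the product of the primes in $(X/2,X]$ exceeds $q$ and one of them will do; otherwise $c=1$ will do. In both cases $c \leq M$ and $Z \leq 5\pi^2T^2/\Delta$.

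Define $\vartheta_0$ by $\vartheta_0(1)=0$ and
\[
y\vartheta_0'(y) = \xi_0(y) := \sqrt{T^2+Zy}-T,
\]
and take $W_j(y) = y^{1/2+it_j}e^{i\vartheta_0(y)}\psi_0(y-1)$. On $[1,5/4]$ we have $H^k\xi_0 \ll_k Z/T \ll T/\Delta$. In \eqref{eq:Q} we have $\xi = t_j+\xi_0$, and the relation $\xi_0^2+2T\xi_0 = Zy$ gives
\[
\xi^2-t_j^2-Zy = 2(t_j-T)\xi_0.
\]
So for $T \leq t_j \leq T+\Delta$, the coefficients of $Q$ and their derivatives are all $O(T)$. Hence \eqref{eq:quasimode} holds with $V = Z/(C_2T)$, for an absolute constant $C_2$.

If $X>1$, then $V \asymp T/\Delta$, and so $V \geq V_0$ by our assumption. If $X \leq 1$ and $V<V_0$, then $\Delta N/q \ll \Delta T$ and \eqref{eq:lower1} suffices. We may thus apply Lemma \ref{lemma:resonance}. It gives an $x \in J$ such that the sequence
\[
a_n = x^{-1/2}e^{i\vartheta_0(n/x)}\psi_0(n/x-1)S(n,\overline{q};c),
\]
which is supported on $[M,2M]$ and does not depend on $j$, satisfies
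\[
\sum_{T \leq t_j \leq T+\Delta}\Big|\sum_n a_n\nu_j(n)n^{it_j}\Big|^2 \gg \varphi(c)^2V\Delta T \asymp \varphi(c)^2\Delta Z.
\]
Since $\sum_{n \bmod c}|S(n,\overline{q};c)|^2 = c\varphi(c)$ and $c \leq M$, we have $|{\bf a}|^2 \ll \varphi(c)$. Therefore $\mathcal{L}_q(\Delta,T,N) \gg \varphi(c)\Delta Z$. This is $\gg \Delta N/q$ if $X \leq 1$, and $\gg T^2X/\log 2q$ if $X>1$, as required. \qed

\end{document}
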